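\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Convex bodies with nearly unconditional sections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\footnotesize
We construct a Banach space with a symmetric basis, not isomorphic to a Hilbert space, each subspace of which is isomorphic to a complemented subspace of the whole space. This gives a negative answer to the long-standing question whether a space must be Hilbertian when all its subspaces have local unconditional structure. Geometrically, there are 1-symmetric convex bodies arbitrarily far from ellipsoids, all of whose central sections have uniformly bounded local unconditional constants. In the opposite direction, we prove that if all central sections and all orthogonal projections of a symmetric convex body are within distance $\lambda$ of unconditional bodies, then the body is within distance $C\lambda^{45}$ of a ball, whatever the dimension. In particular, a Banach space whose subspaces and quotients all have unconditional bases is isomorphic to a Hilbert space.
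\end{abstract}

\section{Introduction}
We write $\ip{x}{y}$ and $|x|$ for the scalar product and the norm of $\R^n$ or $\ell_2$, and $|x|_1=\sum|x_i|$. All spaces are real, all subspaces are closed, and $C,c$ are positive absolute constants that may change from line to line. Convex bodies are origin symmetric and are identified with the normed spaces of which they are the unit balls. Central sections then correspond to subspaces and orthogonal projections to quotients. Both are taken in \emph{all} dimensions, the body itself included. A body is \emph{unconditional} if it is invariant under changes of signs of the coordinates in some basis, and \emph{1-symmetric} if it is also invariant under their permutations. The Banach--Mazur distance is denoted by $d$, and the Euclidean ball by $B_2^n$.

Euclidean spaces can often be recognized from their subspaces. The best known instances are Banach's isometric problem, recently settled by Lu and Yang \cite{LY}, and the homogeneous space problem \cite{Go,KT1}. Myroshnychenko, Ryabogin and Saroglou \cite{MRS} proved that a convex body in $\R^n$, $n\ge3$, with 1-symmetric central hyperplane sections is a ball. They also observed that unconditionality of the sections is not so rigid: it holds for ellipsoids, for bodies of revolution, and for the polar of the sum of an ellipsoid and a ball. All these examples, however, stay within a bounded distance of ellipsoids. One is thus led to the following classical problem.

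\begin{question}\label{q-main}
If all central sections of a convex body are nearly unconditional, is its distance to a ball bounded independently of the dimension? If all subspaces of a Banach space have an unconditional structure, is it isomorphic to a Hilbert space?
\end{question}

The problem has two standard readings. One may ask for unconditional bases, or for the following property, introduced by Gordon and Lewis \cite{GL}.

\begin{definition}
A Banach space $Y$ has \emph{local unconditional structure} (l.u.st.) if there is $\lambda$ such that, for each finite dimensional $F\subset Y$, the inclusion $F\to Y$ equals $WV$ for some operators $V:F\to Z$ and $W:Z\to Y$, where $Z$ is finite dimensional with an unconditional unit ball and $\|V\|\|W\|\le\lambda$. The infimum of such $\lambda$ is denoted by $\chi(Y)$.
\end{definition}

Thus $\chi(K)$ is bounded when $K$ is, up to a constant, a well complemented section of an unconditional body. Complemented subspaces of spaces with unconditional bases have l.u.st.

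Question \ref{q-main} has been studied since the 1970s, and the partial results pointed to an affirmative answer. Suppose that all subspaces of $X$ have l.u.st. Johnson proved that $X$ has weak cotype 2 (see \cite{MP}). Komorowski and Tomczak-Jaegermann, building on \cite{Ke,Bo}, proved that $X$ contains $\ell_2$ \cite{KT1}, and that $X$ is Hilbertian if the hypothesis holds for the larger space $\ell_2(X)$ or $\mathrm{Rad}(X)$ \cite{KT2}. Non-Hilbertian examples were known for weaker hereditary properties, such as the approximation property \cite{J}. Johnson and Szankowski \cite{JS} found such an example with a symmetric basis, and another one which contains complemented copies of all its subspaces. To our knowledge, both readings of Question \ref{q-main} have remained open. We show that for l.u.st.\ the answer is negative.

\begin{theorem}\label{thm-main}
There is a reflexive Banach space $X$ with a 1-symmetric basis, not isomorphic to a Hilbert space, with the following property. For every subspace $Y\subset X$ there are operators $V:Y\to X$ and $W:X\to Y$ with $WV=Id_Y$ and $\|V\|\|W\|\le C$. In particular, every subspace of $X$ is isomorphic to a complemented subspace of $X$, and has l.u.st.
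\end{theorem}

\begin{corollary}\label{cor-1}
There are 1-symmetric convex bodies $K_N\subset\R^N$ such that $d(K_N,B_2^N)\to\infty$, while $\chi(K_N\cap F)\le C$ for every $N$ and every subspace $F\subset\R^N$.
\end{corollary}

By polarity, the same can happen for projections. It cannot happen for sections and projections at once.

\begin{theorem}\label{thm-both}
Let $K\subset\R^n$ be an unconditional convex body. If $\chi\le\lambda$ for all its central sections and all its orthogonal projections, then $d(K,B_2^n)\le C\lambda^{22}$.
\end{theorem}

\begin{corollary}\label{cor-2}
If all central sections and all orthogonal projections of a convex body $K\subset\R^n$ are within distance $\lambda$ of unconditional bodies, then $d(K,B_2^n)\le C\lambda^{45}$.
\end{corollary}

\begin{corollary}\label{cor-3}
Let $E$ be a Banach space with an unconditional basis. If all subspaces and all quotients of $E$ have l.u.st., then $E$ is isomorphic to a Hilbert space. In particular, a Banach space all of whose subspaces and quotients have unconditional bases is isomorphic to a Hilbert space.
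\end{corollary}

The proofs are in Section 3, and Section 4 discusses what remains open. A few words on the method. The norm of $X$ charges the part of a vector which is spread over roughly $n_k^2$ coordinates with the weight $2^k$, where $n_k$ grows extremely fast. The orthogonal projections onto subspaces need not be uniformly bounded in this norm. We therefore steer a vector into $Y$ gradually, one scale at a time, by nearly sparse contractions. They solve, approximately, a backward Riccati recursion, as in linear-quadratic control, and a single energy identity bounds both $V$ and $W$. For Theorem \ref{thm-both} we use subspaces with two dimensional unconditional decompositions, as in \cite{Ke,Bo,KT1}. The new point is that such a subspace can be built inside the support of a single vector which violates the lower $\ell_2$ estimate.

\section{Background}
We refer to \cite{LT,Sc} for the standard facts used below. Let $F$ be finite dimensional. Then $\chi(F)=\chi(F^*)$, and $\chi(F)\le d(F,G)\chi(G)$. If $Id_F$ factors through $Y$ by contractions, then $\chi(F)\le\chi(Y)$. If $\chi(F)<\lambda$, the basis of the space $Z$ gives finitely many $y_k\in F$ and $\varphi_k\in F^*$ such that
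\begin{equation}\label{eq-lust}
x=\sum_k\varphi_k(x)y_k\ ,\qquad \sum_k|\varphi_k(x)|\,|x^*(y_k)|\le\lambda\|x\|\|x^*\|\qquad(x\in F,\ x^*\in F^*)\ .
\end{equation}

Kashin's theorem \cite{Ka} provides a subspace of $\R^m$ of dimension at least $m/2$ on which $|y|_1\ge c\sqrt m\,|y|$. Khintchine's inequality states that $\mathbb E|\sum\epsilon_ia_i|\ge|a|/\sqrt2$ for independent random signs $\epsilon_i$. The zonotope $\sum_k[-z_k,z_k]\subset\R^p$ has volume $2^p\sum_{|J|=p}|\det(z_k)_{k\in J}|$. By James' theorem, a space with a shrinking and boundedly complete basis is reflexive.

For a matrix $T$, let $|T|_1$ be its norm on $\ell_1$. If $T$ is symmetric, its norm on $\ell_2$ is at most $|T|_1$. We need two facts from functional analysis.
\begin{itemize}
\item[(F1)] Let $T_m,G$ be bounded self-adjoint operators (the norms of the $T_m$ may tend to infinity) with $T_mx\to Gx$ for $x$ in a dense subspace. Then $f(T_m)\to f(G)$ strongly for every bounded continuous $f$ \cite[Theorems VIII.25(a) and VIII.20(b)]{RS}.
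\item[(F2)] Let $(\phi_m)$ be bounded in $\ell_\infty(\Omega)$, and suppose that $\lim_m\lim_{\mathcal U}\phi_m=0$ for every ultrafilter $\mathcal U$ on $\Omega$. Then some convex combinations of the $\phi_m$ tend to zero uniformly.
\end{itemize}
To see (F2), note that $\phi_m\to0$ weakly in $C(\beta\Omega)$ by dominated convergence, and apply Mazur's theorem.

\section{Proofs}
We begin with Theorem \ref{thm-main}. The first lemma says that, as far as sparse vectors can tell, a positive contraction can be replaced by a nearly sparse one. It is a uniform relative of Kaplansky's density theorem, and its proof follows the same idea.

\begin{lemma}\label{lem-local}
For every $\varepsilon>0$ there is a positive integer $R=R(\varepsilon)$ with the following property. For every $N$ and every symmetric $N\times N$ matrix $G$ with $0\le G\le I/2$, there are commuting symmetric matrices $D,S$ such that
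$$0\le D\le I\ ,\qquad D^2+S^2=I\ ,\qquad |D|_1,|S|_1\le R\ ,$$
and such that $A=I-D$ satisfies, for all $x\in\R^N$,
\begin{equation}\label{eq-local}
|\ip{(G-A)x}{x}|\le\varepsilon|x|_1^2\ ,\qquad |Ax|^2\le\ip{Gx}{Ax}+\varepsilon|x|_1^2\ .
\end{equation}
\end{lemma}
\noindent Proof. Suppose that for each $R$ there is a counterexample, and let $G$ be the direct sum of these matrices, acting on $\ell_2(\Omega)$. It suffices to find block diagonal $D,S$ for this one operator, with $|D|_1,|S|_1<\infty$. All matrices on $\Omega$ below are block diagonal.

Let $T_m$ retain the entries of $G$ of modulus at least $1/m$, and let $\Gamma_m$ retain those of modulus in $[m^{-2},m^{-1})$, the other entries being replaced by zero. The columns of $G$ have length at most $1/2$. Hence $T_m$ and $\Gamma_m$ have at most $m^4$ non-zero entries in each row, and $|T_m|_1\le m$. Put $f(t)=\min\{\max\{t,0\},1/2\}$, $F_m=f(T_m)$ and
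$$\phi_m(i)=|(F_m-T_m)e_i|+|\Gamma_me_i|+1/m\le3\ .$$
Let $|x|_1=1$. Since the entries of $G-T_m$ are at most $1/m$ in modulus,
\begin{equation}\label{eq-phi1}
|\ip{(G-F_m)x}{x}|\le\sum_i|x_i|\phi_m(i)\ .
\end{equation}
Next, $|F_mx|^2-\ip{Gx}{F_mx}$ equals
$$\ip{(F_m-T_m)x}{F_mx}+\ip{(T_m-G)x}{(F_m-T_m)x}+\ip{(T_m-G)x}{T_mx}\ .$$
The vectors $F_mx$, $T_mx$ and $(T_m-G)x$ have length at most $1/2$. So the first two terms add up to at most $|(F_m-T_m)x|$, and the third is at most $|\Gamma_mx|+m^{-2}|T_mx|_1$. Therefore
\begin{equation}\label{eq-phi2}
|F_mx|^2-\ip{Gx}{F_mx}\le\sum_i|x_i|\phi_m(i)\ .
\end{equation}

We check the hypothesis of (F2). Given $\mathcal U$, let $\hat\Omega$ be the set of maps $p:\Omega\to\Omega$ modulo equality on a set of $\mathcal U$, and let $o$ be the class of the identity. For a matrix $T$ with bounded entries, set $\hat T_{pq}=\lim_{\mathcal U}T_{p(i)q(i)}$. Finite principal submatrices of $\hat G$ are limits of those of $G$, so $0\le\hat G\le I/2$ on $\ell_2(\hat\Omega)$. Likewise, $\hat T_m$ has norm at most $m$. On matrices with a bounded number of non-zero entries in each row, $T\mapsto\hat T$ respects products. Hence $\lim_{\mathcal U}|g(T_m)e_i|=|g(\hat T_m)e_o|$ for polynomials $g$, and so for all continuous $g$. Similarly, $\lim_{\mathcal U}|\Gamma_me_i|=|\hat\Gamma_me_o|$. Thus
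$$\lim_{\mathcal U}\phi_m=|(f(\hat T_m)-\hat T_m)e_o|+|\hat\Gamma_me_o|+1/m\ .$$
Each entry of $\hat T_m$ is either zero or the corresponding entry of $\hat G$, and it is the latter if that entry exceeds $1/m$ in modulus. So $\hat T_me_p\to\hat Ge_p$ for every $p$. The non-zero entries of $\hat\Gamma_m$ are entries of $\hat G$ of modulus at most $1/m$, so $\hat\Gamma_me_o\to0$. By (F1), $f(\hat T_m)e_o\to f(\hat G)e_o=\hat Ge_o$. It follows that $\lim_m\lim_{\mathcal U}\phi_m=0$.

By (F2), some finite convex combination $\sum t_m\phi_m$ is at most $\varepsilon/2$ everywhere. The left hand sides of (\ref{eq-phi1}) and (\ref{eq-phi2}) are convex functions of $F_m$. Consequently $F=\sum t_mF_m$ satisfies (\ref{eq-local}) with $\varepsilon/2$, and $0\le F\le I/2$. By polynomial approximation, $\arccos(I-F)$, whose spectrum lies in $[0,\pi/3]$, is a norm limit of symmetric matrices $\Theta$ with $|\Theta|_1<\infty$. For $\Theta$ close enough to it, $D=\cos\Theta$ and $S=\sin\Theta$ have all the required properties, with $|D|_1,|S|_1\le e^{|\Theta|_1}$. $\square$

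\medskip
We can now define the space. Set $n_0=\rho_0=1$ and, for $k\ge1$,
\begin{equation}\label{eq-parameters}
n_k=8^k\rho_{k-1}n_{k-1}^2\ ,\qquad R_k=R(4^{-k}n_k^{-2})\ ,\qquad \rho_k=3R_k^3\rho_{k-1}\ .
\end{equation}
Note that $n_0+\dots+n_k\le2n_k$. Let $X$ consist of those $x\in\ell_2$ for which
\begin{equation}\label{eq-norm}
\|x\|^2=\inf\Big\{\sum_{k\ge0}J_k(x_k)^2:\ x=\sum_{k\ge0}x_k\Big\}<\infty\ ,\qquad J_k(x)^2=2^k|x|^2+\frac{|x|_1^2}{n_k^2}\ .
\end{equation}
This is an interpolation space between $\ell_1$ and $\ell_2$, of the kind used in \cite{DFJP}. It is a quotient of the $\ell_2$-sum of the spaces $(\ell_1,J_k)$, hence complete. The unit vectors form a 1-symmetric basis, and $|x|\le\sqrt2\|x\|$. We identify $\R^N$ with the span of the first $N$ of them, and denote its unit ball by $K_N$.

\begin{lemma}\label{lem-basic}
The space $X$ is reflexive, and $d(K_N,B_2^N)\to\infty$.
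\end{lemma}
\noindent Proof. For disjointly supported vectors we have $\|\sum x^j\|^2\ge\sum\|x^j\|^2$, because this holds for each $J_k$. So the basis is boundedly complete. The dual norm is $(\sum_kJ_k^*(x^*)^2)^{1/2}$, and $J_k^*(x^*)\le n_k\sup_i|x_i^*|$. Since $\|e_1+\dots+e_N\|=o(N)$, the coordinates of every $x^*\in X^*$ tend to zero. Hence the tails of $x^*$ tend to zero in each $J_k^*$, and, by dominated convergence, in $X^*$. So the basis is shrinking.

Let $x=N^{-1/2}(e_1+\dots+e_N)$. Taking the scalar product of $x$ with its decompositions, we get, for each $m$,
$$1\le\|x\|\Big(2n_mN^{-1/2}+\sum_{k>m}2^{-k/2}\Big)\ .$$
Thus $\|x\|\to\infty$. By the parallelogram law, $d(K_N,B_2^N)\ge\|x\|/\|e_1\|$. $\square$

\begin{proposition}\label{prop-finite}
For every subspace $Y\subset\R^N$ there are linear maps $V:Y\to X$ and $W:X\to Y$ such that $WV=Id_Y$, $\|V\|,\|W\|\le C$, and $|Wx|\le|x|$ for all $x\in X$. The range of $V$ lies in some $\R^M$.
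\end{proposition}

We prepare the proof. Fix $L\ge2$ with $2NL\le n_{L-1}^2$. Let $P$ be the orthogonal projection of $\R^N$ onto $Y$, and put $A_L=(I-P)/2$. For $k=L-1,\dots,1$, in this order, apply Lemma \ref{lem-local} with $\varepsilon=4^{-k}n_k^{-2}$ to
$$G_{k+1}=2(A_{k+1}-A_{k+1}^2)\ ,$$
obtaining $D_k$, $S_k$ and $A_k=I-D_k$. This is legitimate, since $0\le A_{k+1}\le I$ implies $0\le G_{k+1}\le I/2$. It also implies $|G_{k+1}u|\le2|A_{k+1}u|$.

\begin{lemma}\label{lem-energy}
Let $u_1,\dots,u_L\in\R^N$ satisfy $|u_k|_1\le n_k$ for $k<L$, and put $\mathcal A^2=\sum_{k=1}^L2^k|A_ku_k|^2$.
\begin{itemize}
\item[(i)] If $u_L\in Y$, then $\mathcal A^2\le C\big(1+\sum_{k=1}^{L-1}2^k|u_{k+1}-u_k|^2\big)$.
\item[(ii)] In any case, $\mathcal A^2\le C\big(1+|u_1|^2+\sum_{k=1}^{L-1}2^k|u_{k+1}-D_ku_k|^2\big)$.
\end{itemize}
\end{lemma}
\noindent Proof. Put $a_k=|A_ku_k|$ and $\Psi_k=2^k\ip{(A_k-A_k^2)u_k}{u_k}\ge0$. Since $A_L-A_L^2=A_L^2$, we have $\Psi_L=2^La_L^2$. Fix $k<L$, and write $G=G_{k+1}$ and $\delta_k=u_{k+1}-u_k$. Then $\Psi_{k+1}=2^k\ip{Gu_{k+1}}{u_{k+1}}$, and the first inequality in (\ref{eq-local}) gives
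\begin{equation}\label{eq-energy}
2^{-k}(\Psi_{k+1}-\Psi_k)=a_k^2+2\ip{Gu_k}{\delta_k}+\ip{G\delta_k}{\delta_k}+\theta_k\ ,\qquad|\theta_k|\le4^{-k}\ .
\end{equation}

(i) The two middle terms equal $2\ip{Gu_{k+1}}{\delta_k}-\ip{G\delta_k}{\delta_k}$, which is at least $-4a_{k+1}|\delta_k|-|\delta_k|^2/2$. Multiply by $2^k$ and sum. As $a_L=\Psi_L=0$, the Cauchy--Schwarz inequality yields
$$0\ge\mathcal A^2-3\mathcal A\mathcal E-\mathcal E^2/2-1\ ,\qquad\text{where }\ \mathcal E^2=\sum_{k=1}^{L-1}2^k|\delta_k|^2\ .$$

(ii) Write $\delta_k=-A_ku_k+f_k$, so that $f_k=u_{k+1}-D_ku_k$. By the second inequality in (\ref{eq-local}),
$$2\ip{Gu_k}{\delta_k}\le-2a_k^2+2\cdot4^{-k}+2|Gu_k||f_k|\ .$$
Moreover, $|Gu_k|\le2a_{k+1}+(a_k+|f_k|)/2$ and $\ip{G\delta_k}{\delta_k}\le(a_k+|f_k|)^2/2$. So the right hand side of (\ref{eq-energy}) is at most
$$-\tfrac12a_k^2+(2a_k+4a_{k+1})|f_k|+\tfrac32|f_k|^2+3\cdot4^{-k}\ .$$
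Multiply by $2^k$ and sum, using $\Psi_L=2^La_L^2$ and $\Psi_1\le|u_1|^2/2$. With $\mathcal F^2=\sum_{k=1}^{L-1}2^k|f_k|^2$, we obtain
$$\tfrac12\mathcal A^2\le\tfrac12|u_1|^2+5\mathcal A\mathcal F+\tfrac32\mathcal F^2+3\ .$$
In both cases the assertion follows by solving the quadratic inequality. $\square$

\medskip\noindent
Proof of Proposition \ref{prop-finite}: Let $Z_k=(\R^N)^{k+1}$. Its elements are written $(z_0,\dots,z_k)$, and $z_l$ is called the $l$-th layer. We regard $Z_{k-1}$ as the subspace $\{z_k=0\}$ of $Z_k$. Define $w_k:Z_k\to\R^N$ and $v_k:\R^N\to Z_k$ by $w_0=v_0=I$ and, for $1\le k<L$,
$$w_k(z_0,\dots,z_k)=D_kw_{k-1}(z_0,\dots,z_{k-1})+S_kz_k\ ,\qquad v_k=v_{k-1}D_k+w_k^*S_k^2\ .$$
By induction, $w_kw_k^*=I$, $w_kv_{k-1}=D_k$ and $w_kv_k=I$. Also $|v_kx|^2\le2|x|^2$, since
\begin{align*}
|v_kx|^2&=|v_{k-1}D_kx|^2+2\ip{D_k^2x}{S_k^2x}+|S_k^2x|^2\\
&\le2|D_kx|^2+2\ip{(D_k^2+S_k^2)x}{S_k^2x}=2|x|^2\ .
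\end{align*}
From $v_k-v_{k-1}=\big(w_k^*(I+D_k)-v_{k-1}\big)A_k$ we get
\begin{equation}\label{eq-increment}
|(v_k-v_{k-1})x|\le4|A_kx|\ .
\end{equation}
A further induction, using (\ref{eq-parameters}), shows that $|w_k|_1,|w_k^*|_1,|v_k|_1\le\rho_k$.

To each coordinate of the $l$-th layer of $Z_{L-1}$ assign a block of $n_l^2$ coordinates of $X$, all blocks being disjoint. Let $\iota:Z_{L-1}\to X$ send the corresponding unit vector to $1/n_l$ times the indicator of its block. Then $\iota$ is a Euclidean isometry, and $|\iota z|_1\le n_k|z|_1$ for $z\in Z_k$. The $l$-th layer of $\iota^*x$ has $\ell_1$ norm at most $|x|_1/n_l$, and $|\iota^*x|_1\le|x|_1$. Set
$$V=\iota\,v_{L-1}|_Y\ ,\qquad W=P\,w_{L-1}\,\iota^*\ .$$
Clearly $WV=Id_Y$, and $W$ is a Euclidean contraction.

To estimate the norms, take $x\in X$ with $\|x\|<1$, and merge the terms with $k\ge L-1$ of a decomposition in (\ref{eq-norm}). This gives
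\begin{equation}\label{eq-merged}
x=x_0+\dots+x_{L-1}\ ,\qquad\sum_k2^k|x_k|^2\le2\ ,\qquad|x_k|_1\le n_k\quad(k<L-1)\ .
\end{equation}
By the choice of $L$, also $|\iota^*x_{L-1}|_1\le n_{L-1}$. If $x\in\R^N$, we may take all $x_k$ in $\R^N$, and then $|x_{L-1}|_1\le n_{L-1}$.

\emph{The norm of $V$.} Let $x\in Y$ and $u_k=x_0+\dots+x_{k-1}$. Then $|u_k|_1\le2n_{k-1}$ and $u_L=x$, so Lemma \ref{lem-energy}(i) gives $\sum2^k|A_ku_k|^2\le C$. We have $v_{L-1}x=\zeta_0+\dots+\zeta_{L-1}$, where $\zeta_0=x_0$ and
$$\zeta_k=v_ku_{k+1}-v_{k-1}u_k=v_kx_k+(v_k-v_{k-1})u_k\in Z_k\ .$$
By (\ref{eq-increment}), $\sum2^k|\zeta_k|^2\le C$. Furthermore, $|\iota\zeta_k|_1\le4\rho_kn_k^2\le2^{-k}n_{k+1}$. Hence
$$\|Vx\|^2\le\sum_kJ_{k+1}(\iota\zeta_k)^2\le C\ .$$

\emph{The norm of $W$.} Now let $x\in X$ be as in (\ref{eq-merged}). Let $\zeta_k\in Z_k$ be the sum of the layers $0,\dots,k$ of $\iota^*x_k$ and of the $k$-th layer of $\iota^*(x_0+\dots+x_{k-1})$. The last summand has $\ell_1$ norm at most $2\cdot8^{-k}$, and vanishes for $k=0$. Therefore
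$$\iota^*x=\zeta_0+\dots+\zeta_{L-1}\ ,\qquad\sum_k2^k|\zeta_k|^2\le C\ ,\qquad|\zeta_k|_1\le2n_k\ .$$
Put $u_0=0$ and $u_{k+1}=w_k(\zeta_0+\dots+\zeta_k)$ for $0\le k<L$. Then $u_1=\zeta_0$,
$$u_{k+1}-D_ku_k=w_k\zeta_k\quad(k\ge1)\ ,\qquad|u_{k+1}|_1\le4\rho_kn_k\le2^{-k-1}n_{k+1}\ .$$
So Lemma \ref{lem-energy}(ii) gives $\sum_{k=1}^L2^k|A_ku_k|^2\le C$. Write $Wx=Pu_L=\delta_0+\dots+\delta_L$, where $\delta_0=u_1$,
$$\delta_k=u_{k+1}-u_k=w_k\zeta_k-A_ku_k\quad(1\le k<L)\ ,\qquad\delta_L=-2A_Lu_L\ .$$
We have $\sum2^k|\delta_k|^2\le C$. Also $|\delta_k|_1\le2^{-k}n_{k+1}$ for $k<L$, and $|\delta_L|_1\le\sqrt N|\delta_L|\le n_{L+1}|\delta_L|$. Hence $\|Wx\|^2\le\sum_kJ_{k+1}(\delta_k)^2\le C$. $\square$

\medskip
Corollary \ref{cor-1} follows from Lemma \ref{lem-basic} and Proposition \ref{prop-finite}.

\medskip\noindent
Proof of Theorem \ref{thm-main}: It remains to pass to an arbitrary subspace $Y\subset X$. Let $(y_j)$ be dense in its unit ball, and let $Y_m=\mathrm{span}(y_1,\dots,y_m)$, $m\ge2$. Choose a projection $Q_m$ onto an initial set of coordinates with $\|y-Q_my\|\le\|y\|/m$ on $Y_m$. Let $V_m,W_m$ be given by Proposition \ref{prop-finite} for $Q_mY_m$.

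By (\ref{eq-norm}), the unit ball of $X$ lies within Euclidean distance $2^{-k/2}$ of the $\ell_1$ ball of radius $2n_k$. Hence, for each $r$, every vector $V_mQ_my_j$ is within Euclidean distance $1/r$ of a vector with at most $s(r)$ non-zero coordinates, where $s(r)$ does not depend on $m$ or $j$. Enumerate the pairs $(j,r)$, and assign to them disjoint sets of coordinates of sizes $s(r)$. For each $m$, go through the pairs with $j,r\le m$ in this order, and send the coordinates of the corresponding approximation which have not yet been treated into the assigned set. This defines a permutation $\pi_m$ of the basis. Replace $V_m,W_m$ by $\pi_mV_m,W_m\pi_m^{-1}$. Now, for each $j$, the sequence $(V_mQ_my_j)_{m\ge j}$ is relatively compact in $\ell_2$.

Since $X$ is reflexive, we can take weak limits along a free ultrafilter:
$$Vy=\lim V_mQ_my\quad\Big(y\in\bigcup Y_m\Big)\ ,\qquad Wx=\lim W_mx\quad(x\in X)\ .$$
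Both maps have norm at most $C$. The range of $W$ lies in $Y$, because $\mathrm{dist}(W_mx,Y)\le C\|x\|/m$. By compactness, $V_mQ_my_j\to Vy_j$ in the norm of $\ell_2$ along the ultrafilter. As the $W_m$ are Euclidean contractions, $Q_my_j-W_mVy_j\to0$ in $\ell_2$. Thus $WVy_j=y_j$ for all $j$, and we extend $V$ to $Y$ by continuity. $\square$

\medskip
We turn to Theorem \ref{thm-both}. Let $E$ be $\R^n$ with the norm whose unit ball is $K$, in coordinates for which the standard basis is normalized and 1-unconditional. From now on, $\|\cdot\|$ denotes this norm. We may assume that $\chi<\lambda$ for all subspaces and quotients of $E$. The same then holds for $E^*$. The next lemma is essentially known (see \cite{FJ,MP}), and its conclusion is Pisier's property (H) \cite{P} for disjoint vectors. We include a short proof.

\begin{lemma}\label{lem-H}
There is $1\le H\le C\lambda$ such that $\sqrt m/H\le\|x_1+\dots+x_m\|\le H\sqrt m$ for all disjointly supported unit vectors $x_1,\dots,x_m\in E$.
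\end{lemma}
\noindent Proof. Identify the span of the $x_i$ with $\R^m$, taking them as the standard basis, and put $s=\|\sum x_i\|$. Let $F$ be a Kashin subspace, of dimension $p\ge m/2$. Apply (\ref{eq-lust}) to $F$ with each coordinate functional as $x^*$, and add:
$$c\sqrt m\sum_k|\varphi_k(x)|\,|y_k|\le\lambda m\|x\|\le\lambda ms\max_i|x(i)|\ ,\qquad x\in F\ .$$
View the $\varphi_k$ as vectors of $F$. The inequality says that the zonotope $\sum_k|y_k|[-\varphi_k,\varphi_k]$ is contained in $C\lambda s\sqrt m$ times the orthogonal projection onto $F$ of the unit ball of $\ell_1^m$. By Hadamard's inequality and the Cauchy--Binet formula, the volume of the zonotope is at least
$$2^p\sum_{|J|=p}\det(\varphi_k)_{k\in J}\det(y_k)_{k\in J}=2^p\ .$$
The projection of the $\ell_1$ ball is covered by at most $\binom{2m}{p}$ simplices of volume at most $1/p!$, so its volume is at most $(C/m)^p$. Hence $s\ge c\sqrt m/\lambda$.

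For the upper bound, take a norm one functional which norms $\sum x_i$. Let $b_1\ge\dots\ge b_m$ be the norms of its restrictions to the supports of the $x_i$. The lower bound in $E^*$ gives $b_j\le C\lambda/\sqrt j$, and so $s\le\sum b_j\le C\lambda\sqrt m$. $\square$

\medskip
The following lemma is a form of the criterion of Ketonen and Borzyszkowski \cite{Ke,Bo}; compare \cite{KT1}. Put $\Lambda=24\lambda$.

\begin{lemma}\label{lem-three}
Let $f_i^1,f_i^2,f_i^3$, $i\in\mathcal I$, be non-zero vectors of $E$ with pairwise disjoint supports. There is a partition $\mathcal I=\mathcal I_1\cup\mathcal I_2\cup\mathcal I_3$ such that, with upper indices taken modulo $3$,
$$\Big\|\sum_{i\in T}f_i^j\Big\|\le\Lambda\Big(\Big\|\sum_{i\in T}f_i^{j+1}\Big\|+\Big\|\sum_{i\in T}f_i^{j+2}\Big\|\Big)\qquad\text{whenever }T\subset\mathcal I_j\ .$$
\end{lemma}
\noindent Proof. Let $F$ be the span of the vectors $z_i^j=f_i^{j+1}-f_i^{j+2}$, and let $\pi_i^j\in F^*$ be the coefficient of $f_i^j$. Then $\sum_jz_i^j=0$ and $\sum_j\pi_i^j=0$. With $\varphi_k,y_k$ from (\ref{eq-lust}), put
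$$b_i^j=\sum_k|\varphi_k(z_i^j)|\,|\pi_i^j(y_k)|\ .$$
Among three numbers with sum zero, two have at least half the largest modulus. So for each $i$ and $k$ there is $j$ with $|\varphi_k(z_i^j)||\pi_i^j(y_k)|\ge\frac14|\varphi_k(z_i^1)||\pi_i^2(y_k)|$. Since $\sum_k\varphi_k(z_i^1)\pi_i^2(y_k)=\pi_i^2(z_i^1)=1$, we get $\sum_jb_i^j\ge1/4$. Place $i$ in a class $\mathcal I_j$ with $b_i^j\ge1/12$.

Let $T\subset\mathcal I_j$, and let $t_i$ be the values at $f_i^j$ of a norm one functional which norms $\sum_Tf_i^j$. By unconditionality, $x^*=\sum_T\epsilon_i't_i\pi_i^j$ has norm at most $1$ for any signs $\epsilon_i'$. Apply (\ref{eq-lust}) to $x^*$ and $x=\sum_T\epsilon_iz_i^j$, and average over independent signs. The inequalities of Khintchine and Cauchy--Schwarz give
$$\frac1{24}\Big\|\sum_Tf_i^j\Big\|\le\frac12\sum_T|t_i|b_i^j\le\lambda\Big\|\sum_Tz_i^j\Big\|\ .\qquad\square$$

\medskip\noindent
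Proof of Theorem \ref{thm-both}: We show that $|a|\le C\lambda^{11}\|a\|$ for all $a\in E$. The same inequality in $E^*$ then gives $\|a\|\le C\lambda^{11}|a|$, and the theorem follows. Put
$$\kappa=48H^2\Lambda^2\ ,\qquad\eta=(24H^3\Lambda^2)^{-1}\ ,$$
and let $r$ be the least integer with $2^r\ge6H\kappa$. We may assume that $a\ge0$. Round its non-zero coordinates down to powers of $2$, and keep only those whose exponents lie in a suitable residue class modulo $r$. This does not increase $\|a\|$, and decreases $|a|$ by a factor of at most $2\sqrt r\le C\lambda$. It is therefore enough to prove $\|a\|\ge c\lambda^{-10}$ when $|a|=1$ and all ratios of non-zero coordinates are integer powers of $2^r$. We may also assume that $\|a\|\le1/(10\kappa)$.

Denote by $a_S$ the restriction of $a$ to $S$. Call a non-empty subset $S$ of the support \emph{thin} if $\|a_S\|\le|a_S|/\kappa$. If $S$ is thin and $a$ is constant on $T\subset S$, then $|a_T|\le H\|a_T\|\le|a_S|/48$ by Lemma \ref{lem-H}. Hence $S$ splits into sets $S'$ and $S''$ such that
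\begin{equation}\label{eq-split}
|a_{S'}|^2,\ |a_{S''}|^2\ge|a_S|^2/3\ ,\qquad\max_{S''}a\le2^{-r}\min_{S'}a\ .
\end{equation}
The whole support $\Sigma$ is thin, so it splits into $\Sigma'$ and $\Sigma''$. Inside $\Sigma'$, take a maximal disjoint family $(S_\alpha)$ of thin sets that are minimal under inclusion. The rest of $\Sigma'$ is not thin, so $a$ has length at most $\kappa\|a\|\le1/10$ there. Thus $\sum|a_{S_\alpha}|^2\ge1/4$. Let $\mathcal I=\bigcup S_\alpha'$. By (\ref{eq-split}) and minimality,
\begin{equation}\label{eq-groups}
|a_{\mathcal I}|^2\ge\frac1{12}\ ,\qquad\|a_{S_\alpha'}\|\le\frac2\kappa|a_{S_\alpha'}|\ ,\qquad\|a_{S_\alpha''}\|\ge\frac1{2\kappa}|a_{S_\alpha'}|\ .
\end{equation}

We define three sequences indexed by $\mathcal I$. The first is $f_i^1=a_ie_i$.

For the second, fix $\alpha$, and put $\mu=\min_{S_\alpha'}a$ and $t=\mu/(6H\kappa)$. The coordinates of $a_{S_\alpha''}$ are at most $t$, and its norm exceeds $t$. Adding coordinates one at a time, we cut it into $M\ge1$ disjoint pieces with norms in $[t,2t]$ and a remainder of norm less than $t$. By Lemma \ref{lem-H}, $\|a_{S_\alpha''}\|\le3Ht\sqrt M$, so (\ref{eq-groups}) gives $M\ge|a_{S_\alpha'}|^2/\mu^2$. We can therefore allot $(a_i/\mu)^2$ pieces to each $i\in S_\alpha'$, using no piece twice. Let $f_i^2$ be $\kappa/\Lambda$ times their sum. By Lemma \ref{lem-H} and unconditionality,
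\begin{equation}\label{eq-second}
\frac{|a_T|}{6H^2\Lambda}\le\Big\|\sum_Tf_i^2\Big\|\le\frac{|a_T|}{3\Lambda}\quad(T\subset S_\alpha')\ ,\qquad\Big\|\sum_Tf_i^2\Big\|\le\frac\kappa\Lambda\|a\|\quad(T\subset\mathcal I)\ .
\end{equation}

For the third, put $\nu=\min_{\Sigma'}a$. By (\ref{eq-split}), $\Sigma''$ has at least $\nu^{-2}$ elements. Allot $(a_i/\nu)^2$ of them to each $i\in\mathcal I$, again without repetition, and let $f_i^3$ be $\eta\nu$ times the indicator of the allotted set. Then
\begin{equation}\label{eq-third}
\frac\eta H|a_T|\le\Big\|\sum_Tf_i^3\Big\|\le\eta H|a_T|\qquad(T\subset\mathcal I)\ .
\end{equation}

All these vectors are disjointly supported, so Lemma \ref{lem-three} applies. For $i\in\mathcal I_1$ it would give $a_i\le(1/3+\Lambda\eta H)a_i<a_i$. Hence $\mathcal I_1$ is empty. For $T=\mathcal I_2\cap S_\alpha'$, it gives, by (\ref{eq-groups})--(\ref{eq-third}),
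$$|a_T|\le6H^2\Lambda^2\Big(\frac2\kappa+\eta H\Big)|a_{S_\alpha'}|=\frac12|a_{S_\alpha'}|\ .$$
Consequently $|a_{\mathcal I_3}|^2\ge\frac34|a_{\mathcal I}|^2\ge\frac1{16}$. Finally, for $T=\mathcal I_3$ we get
$$\frac\eta{4H}\le(\Lambda+\kappa)\|a\|\ .$$
Thus $\|a\|\ge cH^{-6}\Lambda^{-4}\ge c\lambda^{-10}$. $\square$

\medskip\noindent
Proof of Corollary \ref{cor-2}: Take an unconditional body $K'$ with $d(K,K')\le\lambda$. Its sections and projections are within distance $\lambda$ of those of $K$, so they satisfy $\chi\le\lambda^2$. Apply Theorem \ref{thm-both} to $K'$. $\square$

\medskip\noindent
Proof of Corollary \ref{cor-3}: Renorm $E$ so that its basis is normalized and 1-unconditional. We claim that there are $m$ and $\lambda$ such that $\chi\le\lambda$ for all subspaces and quotients of $\mathrm{span}(e_m,\dots,e_n)$, for all $n\ge m$. Otherwise, there are spans $E_j$ of successive intervals of the basis and subspaces $F_j\subset E_j$ such that $\chi(F_j)\to\infty$ or $\chi(E_j/F_j)\to\infty$. Let $Y$ be the closed span of the $F_j$. The coordinate projections show that the identities of $F_j$ and $E_j/F_j$ factor by contractions through $Y$ and $E/Y$, respectively. So $Y$ or $E/Y$ fails l.u.st., which proves the claim. By the estimates in the proof of Theorem \ref{thm-both}, $(e_i)_{i\ge m}$ is equivalent to the unit vector basis of $\ell_2$. $\square$

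\section{Further remarks and open problems}
$\S$ 1. By Corollary \ref{cor-3}, the space $X$ of Theorem \ref{thm-main} has a quotient without l.u.st. By duality, every quotient of $X^*$ has l.u.st., while some subspace of $X^*$ does not. So neither half of the hypothesis of Theorem \ref{thm-both} or Corollary \ref{cor-3} can be dropped. Nor can the conclusion of Theorem \ref{thm-both} be improved to ``$K$ is an ellipsoid'' when $\lambda=1$, as origin symmetric bodies of revolution show.

\medskip\noindent
$\S$ 2. We have not settled Question \ref{q-main} when it is asked for unconditional bases and for subspaces only. Theorem \ref{thm-main} shows that an affirmative answer cannot be obtained by finding subspaces without l.u.st., which is the route taken in \cite{Ke,Bo,KT1,KT2}. It also provides a natural candidate for a counterexample.

\begin{question}
Does every subspace of $X$ have an unconditional basis? Are the central sections of the bodies $K_N$ within a bounded distance of unconditional bodies?
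\end{question}

By Theorem \ref{thm-main}, it suffices to answer the first question for complemented subspaces of $X$.

\medskip\noindent
$\S$ 3. Lemma \ref{lem-local} was proved by compactness, so we have no explicit rate for the growth of $d(K_N,B_2^N)$.

\begin{question}
How large can $d(K,B_2^n)$ be, if $\chi\le\lambda$ for all central sections of $K$? What is the best exponent in Theorem \ref{thm-both}, and does that theorem hold when $K$ itself is only assumed to satisfy $\chi(K)\le\lambda$?
\end{question}

\end{document}
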